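# Sharp trace theorems for Hardy and Bergman spaces of Dirichlet series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how the Hardy spaces $\mathcal H^p$ of Dirichlet series behave at the critical line when $p\ne2$. For $p<2$, the local embedding constant for polynomials of length $N$ is $\exp(\Theta((\log\log N)^{1/3}))$. For $p>2$, every function in $\mathcal H^p$ has a positive amount of smoothness on the critical line, and we find the exact exponent. For the Bergman spaces $\mathcal A^p_\beta$ we prove the local embedding for all $0<p<\infty$. We deduce results on zero sets, interpolation and Carleson measures.

## 1. Introduction

The letter $q$ always denotes a prime. The Bohr lift of a Dirichlet polynomial $f(s)=\sum c_m m^{-s}$ is the polynomial $F$ in $z=(z_q)$ with $F((q^{-s})_q)=f(s)$. Let $\mu_1$ be Haar measure on $\mathbb T^\infty$. For $\alpha>1$, let $\mu_\alpha$ be the product of the measures $\frac{\alpha-1}{\pi}(1-|z_q|^2)^{\alpha-2}dA(z_q)$ on $\mathbb D$.

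For $0<p<\infty$ and $\beta>0$, the spaces $\mathcal H^p$ and $\mathcal A^p_\beta$ are the completions of the Dirichlet polynomials under $\|f\|_p=\|F\|_{L^p(\mu_1)}$ and $\|F\|_{L^p(\mu_{\beta+1})}$, respectively. Their elements are analytic in $\mathbb C_{1/2}=\{\Re s>1/2\}$. Put
$$M_r(f,\sigma)=\sup_{\tau\in\mathbb R}\Big(\int_\tau^{\tau+1}|f(\sigma+it)|^r dt\Big)^{1/r},\qquad
\Lambda_p(N)=\sup_{0\neq f=\sum_{m\le N}c_m m^{-s}}\frac{M_p(f,\frac12)^p}{\|f\|_p^p}.$$

### Previous results

Much of the operator theory of these spaces rests on estimates near the line $\Re s=1/2$. An example is Bommier-Hato's study of Volterra operators and Hankel forms [BH].

* **$p=2$.** Here $\Lambda_2$ is bounded [HLS]. The bounded zero sets and bounded interpolating sequences are the classical ones [Se, OS]. Saksman and Seip [SS, §2] asked how these facts, and the description of Carleson measures, extend to other $p$.
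* **$p>2$.** Chen, Fang, Guo, Hou, Shao and Zhou [C+] recently proved that $\Lambda_p$ is bounded.
* **$p<2$.** Harper's theorem [Ha] gives $\Lambda_p(N)\gtrsim_p(\log\log N)^{p/4}$. Allu and Mondal [AM] deduced that $\mathcal H^p$ is not locally contained in the Nevanlinna class. The upper bounds known to me lose a power of $\log N$ or of $1/\varepsilon$. For example, [BB] gives $M_p(f,\frac12+\varepsilon)^p\lesssim\varepsilon^{p/2-1}\|f\|_p^p$ for $1\le p<2$. Perfekt [Pe] proved a Fejér–Riesz inequality on horizontal segments for $p=1$.
* **Bergman spaces.** The local embedding is known for $p=2$ ([Ol]; see [BH, Lemma 1]), and hence for even $p$.

### New results

**Theorem 1.** (a) *Fix $p_0>0$. Uniformly for $p_0\le p<2$ and $N\ge3$,*
$$\log\big(2\Lambda_p(N)\big)\asymp 1+\big((2-p)^2\log\log N\big)^{1/3}.$$

(b) *There is an absolute constant $C$ such that, for all $p>0$, $f\in\mathcal H^p$ and $0<\varepsilon\le\frac12$,*
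$$M_p(f,\tfrac12+\varepsilon)^p\le \exp\big(C(\log\tfrac1\varepsilon)^{1/3}\big)\|f\|_p^p.$$
*For each $p<2$ there are $f\in\mathcal H^p$ and $c>0$ with $\int_0^1\log|f(\frac12+e^{-n}+it)|\,dt\ge cn^{1/3}$ for all large integers $n$.*

For $p>2$ and $0\le\theta\le1$, put
$$\frac1{r_\theta}=\frac{1-\theta}2+\frac\theta p,\qquad D(\theta)=\frac1{r_\theta}-2^{\theta-1}p^{-\theta},\qquad D_{p,r}=\max_{r_\theta\ge r}D(\theta).$$
By the AM–GM inequality, $0<D_{p,r}<\frac12$ when $0<r<p$.

**Theorem 2.** *Let $2<p<\infty$ and $0<r<p$. Then*
$$M_r(f',\tfrac12+\varepsilon)\lesssim\varepsilon^{D_{p,r}-1}\|f\|_p\qquad(f\in\mathcal H^p,\ 0<\varepsilon\le1),$$
*and $D_{p,r}$ cannot be replaced by any larger number.*

Thus boundary functions are locally Hölder continuous of order $D_{p,r}$ in the $L^r$ sense. For $r\le2$,
$$D_{p,r}=\frac{\lambda\log\lambda-\lambda+1}{p},\qquad \lambda=\frac{p/2-1}{\log(p/2)}.$$
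In particular $4D_{4,2}=0.08607\ldots$ is the exponent in the Erdős multiplication table problem [Fo].

**Theorem 3.** *For $\beta>0$, $0<p<\infty$ and $f\in\mathcal A^p_\beta$,*
$$\int_0^1\!\!\int_0^1|f(\tfrac12+\varepsilon+it)|^p\,\varepsilon^{\beta-1}\,dt\,d\varepsilon\le C_\beta\|f\|^p_{\mathcal A^p_\beta}.$$

In the next statement, $\nu$ is a finite measure on $\mathbb C_{1/2}$ with bounded support, and $Q$ ranges over the squares $(\frac12,\frac12+\ell]\times[\tau,\tau+\ell]$ with $\ell\le\frac12$. We call $\nu$ a Carleson measure for $\mathcal H^p$ or $\mathcal A^p_\beta$ if that space embeds boundedly in $L^p(\nu)$.

**Corollary 4.**

(a) *Let $p<2$. The zeros $\rho$ of a nonzero $f\in\mathcal H^p$ satisfy*
$$Z_f(\varepsilon):=\sum_\rho\frac{(\Re\rho-\frac12-\varepsilon)_+}{|\rho|^2}=O\big((\log\tfrac1\varepsilon)^{1/3}\big)\qquad(\varepsilon\to0),$$
*and $Z_f(\varepsilon)\asymp(\log\frac1\varepsilon)^{1/3}$ for some $f\in\mathcal H^p$.*

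(b) *There is a bounded interpolating sequence $S$ for the classical Hardy spaces of $\mathbb C_{1/2}$ such that no nonzero $f\in\bigcup_{p>2}\mathcal H^p$ vanishes at all but finitely many points of $S$. So the classical descriptions of zero sets and of interpolating sequences fail for every $p>2$.*

(c) *If $\nu(Q)\lesssim\ell\exp(-C(\log\frac1\ell)^{1/3})$ with a sufficiently large absolute $C$, then $\nu$ is a Carleson measure for every $\mathcal H^p$. For $p<2$ this is false when $C$ is replaced by a small enough $c_p>0$.*

(d) *For all $p,\beta>0$, $\nu$ is a Carleson measure for $\mathcal A^p_\beta$ if and only if $\nu(Q)\lesssim\ell^{\beta+1}$.*

I do not determine the constant in the exponent in Theorem 1, and (c) is not a full characterization of Carleson measures.

**Sources of the method.** Lemma 5 is Perfekt's localization lemma [Pe], extended to all $p$ and $\alpha$. We apply it to sets of very small measure and control their overlap by a first-moment argument. The lower bound in Theorem 1 is inspired by the slowdown of branching Brownian motion with decreasing variance, found by Fang and Zeitouni [FZ]. It uses a tilted measure as in [Ha]. The results of [Ha] and [C+] are not needed.

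## 2. Preliminaries

All norms are invariant under vertical translation, so it suffices to estimate integrals over $0\le t\le1$. For upper bounds we may assume that $f$ is a polynomial.

The symbols $\mathbb P,\mathbb E$ refer to $\mu_\alpha$, with $\alpha=1$ outside §2 and §7. The symbol $\mathbf E$ is expectation over auxiliary independent standard complex Gaussians $X_t$. They satisfy $\mathbf E|\sum X_tb_t|^p=\Gamma(1+\frac p2)(\sum|b_t|^2)^{p/2}$.

Put $\mathcal P_k=\{q:\log q\le e^k\}$, so that $\mathcal P_{-1}=\emptyset$. For $k\ge0$ put
$$I_k=\mathcal P_k\setminus\mathcal P_{k-1},\qquad \sigma_k=\tfrac12-\tfrac14e^{-k},\qquad x_t^k=\big(q^{-1/2-it}\mathbf 1_{q\in\mathcal P_k}\big)_q .$$
Write $\langle z,y\rangle=\sum z_q\bar y_q$ and $\|y\|^2=\langle y,y\rangle$. Mertens' estimates give
$$\sum_{q\in I_k}\frac1q\asymp1,\qquad \sum_{q\in\mathcal P_k}\frac1q=k+c_0+O(e^{-k}),\qquad\sum_{q\in\mathcal P_k}\frac{\log q}q\lesssim e^k.\tag{1}$$
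Moreover,
$$\langle x_t^k,x_u^l\rangle=\min\Big\{k,\,l,\,\log\frac1{|t-u|}\Big\}+O(1)\qquad(t,u\in[0,1]).\tag{2}$$
Indeed, for $\log q\le1/|t-u|$ we may replace $q^{-i(t-u)}$ by $1$, by (1). By the prime number theorem, the remaining primes contribute $\int e^{-i(t-u)y}\,dy/y+O(1)$, with the integral taken over an interval in $y\ge1/|t-u|$. This is $O(1)$.

We work with finitely many variables $z_q$, $q\in\mathcal P_n$. For $0\le k\le n$, call a vector $a$ **$(k,t)$-admissible** if it has one of these forms:

1. $a_q=q^{-1/2-\varepsilon-it}$ for all $q\in\mathcal P_n$, where $e^{-k-1}\le\varepsilon\le e^{-k}$;
2. $a_q=q^{-\sigma-it}\mathbf 1_{q\in\mathcal P_k}$, where $\sigma\in\{\sigma_k,\frac12\}$.

In both cases (1) gives
$$|a_q|\le\min\{2^{-1/4},2q^{-1/2}\},\qquad\sum_q\frac{|a_q-(x_t^k)_q|}{\sqrt q}\lesssim1,\qquad\prod_q(1-|a_q|^2)\asymp e^{-k}.\tag{3}$$

Let $\varphi_a(w)_q=\varphi_{a_q}(w_q)=(a_q+w_q)/(1+\bar a_qw_q)$. A set $A$ is *circled* if $\lambda A=A$ for all $\lambda\in\mathbb T$.

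**Lemma 5.** *If $a\in\mathbb D^{\mathcal P_n}$, $A$ is a circled Borel set, $F$ is a polynomial and $p>0$, then*
$$\mu_\alpha(A)\,|F(a)|^p\prod_q(1-|a_q|^2)^\alpha\le\int_{\varphi_a(A)}|F|^p\,d\mu_\alpha.$$

*Proof.* The right side equals $\int_A U\,d\mu_\alpha$, where $U(w)=|F(\varphi_a(w))|^p\prod|\varphi'_{a_q}(w_q)|^\alpha$. Since $A$ is circled, we may replace $U(w)$ by the mean of $U(\lambda w)$ over $\lambda\in\mathbb T$. By subharmonicity this mean is at least $U(0)$. ∎

To construct circled sets we need a tail bound that holds for all rotations at once.

**Lemma 6.** *Let $a$ be $(k,t)$-admissible, $|y_q|\le2q^{-1/2}$, $c>0$ and $B\in\mathbb R$. Then*
$$\mathbb P\Big(\max_{\lambda\in\mathbb T}\Re\langle\varphi_a(\lambda w)-x_t^k,\,y\rangle\ge B\Big)\le C_{\alpha,c}(1+\|y\|)\exp\Big(\frac{c^2\|y\|^2}{\alpha}-2cB\Big).$$

*Proof.* Let $g=\prod g_q$, where $g_q(w_q)=\exp\big(2c\Re[(\varphi_{a_q}(w_q)-a_q)\bar y_q]\big)$. The variable $\varphi_{a_q}(w_q)-a_q=w_q+O(q^{-1/2})$ has mean zero, and $\mathbb E|w_q|^2=1/\alpha$. Taylor expansion gives $\mathbb Eg_q=1+c^2|y_q|^2/\alpha+O(q^{-3/2})$. Hence $\mathbb Eg\lesssim e^{c^2\|y\|^2/\alpha}$.

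Let $Y_q=\partial_\theta\log g_q(e^{i\theta}w_q)|_{\theta=0}$. Then $|Y_q|\lesssim|y_q|$, and $\mathbb E[g_qY_q]=0$ by rotation invariance. By independence, $\mathbb E[g(\sum Y_q)^2]\lesssim\|y\|^2\,\mathbb Eg$.

A $2\pi$-periodic $C^1$ function satisfies $\max h\le\frac1{2\pi}\int_0^{2\pi} h+\int_0^{2\pi}|h'|$. Rotation invariance and Cauchy–Schwarz therefore give
$$\mathbb E\max_\lambda g(\lambda w)\le\mathbb Eg+2\pi\,\mathbb E\big[g\,\big|{\textstyle\sum}Y_q\big|\big]\lesssim(1+\|y\|)\,\mathbb Eg.$$
Finally $\langle a-x_t^k,y\rangle=O(1)$ by (3). Apply Markov's inequality. ∎

## 3. The upper bound in Theorem 1 for fixed $p$

**Proposition 7.** *There are absolute constants $L_0,C$ with the following property. Let $L\ge L_0+k^{1/3}$. For $t\in[0,1]$ let $a(t)$ be $(k,t)$-admissible, with $\varepsilon$ or $\sigma$ independent of $t$. Then there are sets $E_t\subset\mathbb T^{\mathcal P_n}$ such that*
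$$|F(a(t))|^p\le Ce^{k+Ck/L^2}\int_{E_t}|F|^p\,d\mu_1\quad\text{for all polynomials }F\text{ and all }p>0,\tag{4}$$
$$e^k\,|\{t\in[0,1]:z\in E_t\}|\le e^{CL}\quad\text{for every }z.\tag{5}$$

*Proof. Step 1: a circled set.* Let $T_t$ consist of those $w$ for which
$$|\langle w,x_t^h\rangle|\le L\quad\text{and}\quad\Big|\sum_{q\in\mathcal P_h}\overline{a_q(t)}\,q^{-1/2+it}w_q^2\Big|\le L\qquad(0\le h\le k).$$
This set is circled. We claim that
$$\mathbb P(T_t)\gtrsim e^{-Ck/L^2}\ge e^{-CL}.\tag{6}$$

Divide $\mathcal P_k$ into $O(1+k/L^2)$ consecutive groups, each with $\sum1/q\le L^2/8$. By Kolmogorov's inequality, with probability at least $\frac12$ all partial sums of $\sum w_qq^{-1/2+it}$ within a given group have modulus at most $L/2$. This event is invariant under a common rotation of the variables of the group.

Let $S$ be the sum over the earlier groups and $S'$ the sum over this group. Given the earlier variables, with probability at least $\frac16$ the event above occurs and $S'$ makes an angle at most $\pi/3$ with $-S$. In that case $|S+S'|\le\max(|S|,|S'|)$. If this happens for every group, then all partial sums have modulus at most $L$. So the first family of conditions holds with probability $\gtrsim e^{-Ck/L^2}$.

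The coefficients in the second family are $O(1/q)$. By Hoeffding's inequality, that family fails with probability $O((k+1)e^{-cL^2})$. Since $k\le L^3$, this proves (6) when $L_0$ is large.

We have $\varphi_{a_q}(w_q)=a_q+w_q-\bar a_qw_q^2+O(1/q)$. So (2) and (3) show, for large $L_0$, that
$$\varphi_{a(t)}(T_t)\subset\Omega_t:=\{z:\ |\Re\langle z,x_t^h\rangle-h|\le2L\ \text{ for }0\le h\le k\}.$$

*Step 2: counting overlaps.* Define the rotation invariant function
$$N_t(w)=e^k\,\big|\{u\in[0,1]:\varphi_{a(t)}(\lambda w)\in\Omega_u\text{ for some }\lambda\in\mathbb T\}\big|.$$
Given $u$, put $h=\min\{k,\lfloor\log\frac1{|t-u|}\rfloor\}$, $j=k-h$ and $y=x_u^k-x_u^h$. By (2), $\|y\|^2=j+O(1)$ and $\langle x_t^k,y\rangle=O(1)$. Every $z\in\Omega_u$ satisfies $\Re\langle z,y\rangle\ge j-4L$.

By Lemma 6 with $c=1$, the point $u$ is counted in $N_t$ with probability $\lesssim\sqrt{1+j}\,e^{8L-j}$. The points $u$ with a given $h$ have measure at most $2e^{-h}$. Hence
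$$\mathbb EN_t\lesssim(k+1)^{3/2}e^{8L}.$$

By (6) and Markov's inequality, the circled set $A_t=\{w\in T_t:N_t(w)\le e^{CL}\}$ has measure at least $\frac12\mathbb P(T_t)$ if $C$ is large. Put $E_t=\varphi_{a(t)}(A_t)$. These sets are jointly Borel in $(t,z)$. Lemma 5 and (3) give (4).

If $z$ lies in some $E_t$, then $e^k|\{u:z\in\Omega_u\}|\le e^{CL}$ by the definition of $A_t$. Since $E_u\subset\Omega_u$, this gives (5). ∎

Integrate (4) in $t$, use (5), and take $L=L_0+k^{1/3}$. We obtain
$$\int_0^1|F(a(t))|^p\,dt\le Ce^{Ck^{1/3}}\|f\|_p^p.$$
Vectors of type 1 give the upper bound in Theorem 1(b). Vectors of type 2, with $\sigma=\frac12$ and $k=\lceil\log\log N\rceil$, give the upper bound in Theorem 1(a) for $p\le\frac32$.

## 4. The upper bound as $p\to2$

Suppose $f$ involves only primes in $\mathcal P_n$. Write $f=c_1+\sum_{k=0}^nf_k$, where $f_k$ collects the terms whose largest prime factor lies in $I_k$. Let $\mathbb E_k$ be conditional expectation given $(z_q)_{q\in\mathcal P_k}$. The Bohr lifts $F_k=\mathbb E_kF-\mathbb E_{k-1}F$ are martingale differences.

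Let $F_{k,t}$ be the polynomial obtained from $F_k$ by substituting $z_q=q^{-\sigma_k-it}$ for $q\in I_k$ only. Its value at the type 2 vector with $\sigma=\sigma_k$ is $f_k(\sigma_k+it)$.

**Lemma 8.** *Pointwise on the torus,*
$$\sup_t|F_{k,t}|^2+e^k\int_0^1|F_{k,t}|^2dt\lesssim(\mathbb E_{k-1}|F_k|)^2.$$

*Proof.* Fix the variables in $\mathcal P_{k-1}$. Then $F_{k,t}=\sum b_mm^{-\sigma_k-it}$, where $m>1$ runs over products of primes in $I_k$. With $d$ the divisor function, Helson's inequality [He] states that $\sum|b_m|^2/d(m)\le\|\sum b_mm^{-s}\|_1^2$. Here the right side is $(\mathbb E_{k-1}|F_k|)^2$.

We have
$$1+\sum_md(m)m^{-2\sigma_k}=\prod_{q\in I_k}(1-q^{-2\sigma_k})^{-2}\lesssim1,$$
so Cauchy–Schwarz bounds the supremum.

Next write $m=m'q$ and use $d(m)\le2d(m')$. Chebyshev's bound gives, uniformly in $j$,
$$\sum_{e^j<m\le e^{j+1}}d(m)m^{-2\sigma_k}\lesssim\sup_{Y>0}\sum_{q\in I_k,\ Y<q\le eY}\frac1q\lesssim e^{-k}.$$
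Majorizing $\mathbf 1_{[0,1]}$ by a Fejér kernel gives
$$\int_0^1|F_{k,t}|^2dt\lesssim\sum_j\Big(\sum_{e^j<m\le e^{j+1}}|b_m|m^{-\sigma_k}\Big)^2.$$
Apply Cauchy–Schwarz to each inner sum. ∎

Now let $\frac32\le p<2$ and $n=\lceil\log\log N\rceil$. Put
$$L=L_0+\Big(\frac n{2-p}\Big)^{1/3},\qquad K=\big((2-p)^2n\big)^{1/3}.$$
Then $n/L^2\le K$ and $(2-p)L\le L_0+K$.

For each $k\le n$, let $E_{k,t}$ be the sets of Proposition 7 for $\sigma=\sigma_k$. Apply (4) to $F_{k,t}$, and then use Hölder's inequality, (5) and Lemma 8:
$$\begin{aligned}\sum_k\int_0^1|f_k(\sigma_k+it)|^pdt&\lesssim e^{Cn/L^2}\,\mathbb E\sum_ke^k\int_0^1|F_{k,t}|^p\,\mathbf 1_{E_{k,t}}\,dt\\
&\lesssim e^{Cn/L^2}\big((n+1)e^{CL}\big)^{1-p/2}\,\mathbb E\Big(\sum_k(\mathbb E_{k-1}|F_k|)^2\Big)^{p/2}\\
&\lesssim e^{CK}\|f\|_p^p.\end{aligned}\tag{7}$$
The last step uses $n\le L^3$ and the inequalities of Stein [St, Ch. IV] and Burkholder [Bu],
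$$\Big\|\Big(\sum(\mathbb E_{k-1}|F_k|)^2\Big)^{1/2}\Big\|_p\lesssim\Big\|\Big(\sum|F_k|^2\Big)^{1/2}\Big\|_p\lesssim\|F\|_p.$$
Their constants are bounded for $\frac32\le p\le2$.

It remains to reassemble $f$. Choose a Schwartz function $\psi$ such that $\int\psi(u)e^{i\xi u}du$ equals $e^{-\xi/4}$ for $\xi\ge1/e$ and vanishes for $\xi\le\frac14$. Put $\psi_k(u)=e^k\psi(e^ku)$ and $h_k(t)=f_k(\sigma_k+it)$. All terms of $f_k$ have $\log m\ge e^{k-1}$, so
$$f(\tfrac12+it)=c_1+\sum_k(\psi_k*h_k)(t).$$

The map $(h_k)\mapsto\sum\psi_k*h_k$ is bounded from $\ell^1(L^1)$ to $L^1$, and by Plancherel from $\ell^2(L^2)$ to $L^2$. By interpolation it is bounded from $\ell^p(L^p)$ to $L^p$. Apply this to the functions $h_k\mathbf 1_{[-1,2]}$.

On $[0,1]$ the remaining parts contribute $O(\sum_ke^{-k}M_1(f_k,\sigma_k))$, by the decay of $\psi$. Also $|c_1|\le\|f\|_p$. Thus (7) and its vertical translates give $\Lambda_p(N)\lesssim e^{CK}$. This completes the upper bounds in Theorem 1.

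## 5. The lower bounds in Theorem 1

**Proposition 9.** *Let $\frac12\le p<2$, $n\ge1$ and $\mathcal T_n=e^{-n}\mathbb Z\cap[0,1]$. There are finite Euler products $g_t$, $t\in\mathcal T_n$, with Bohr lifts $G_t$, such that, with absolute constants,*
$$\sum_t|g_t(\tfrac12+\varepsilon+iu)|^2\gtrsim1\qquad(0\le\varepsilon\le e^{-n},\ 0\le u\le1),\tag{8}$$
$$\mathbb E\Big(\sum_t|G_t|^2\Big)^{p/2}\lesssim\exp\big(-c((2-p)^2n)^{1/3}\big).\tag{9}$$

*Proof.* Let $\eta=(2-p)/p\le3$. Taking principal powers of each Euler factor, define
$$H_{k,t}(z)=\prod_{q\in\mathcal P_k}\frac{1-1/q}{1-q^{-1/2+it}z_q},\qquad G_t=H_{n,t}\prod_{k=1}^nH_{k,t}^{\eta/n}.$$
If $\Re s\ge\frac12$ and $|s-\frac12-it|\le2e^{-n}$, then
$$|\log H_{k,t}((q^{-s})_q)|\lesssim e^{-n}\sum_{q\in\mathcal P_k}\frac{\log q}q\lesssim1.$$
This proves (8).

Put
$$S_k(t)=\log|H_{k,t}|^2,\qquad S^*=\max_{0\le k\le n}\ \max_{0\le t\le1}S_k(t).$$
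We have $\mathbb E|H_{k,t}|^2\asymp e^{-k}$. With $m$ running over products of primes in $\mathcal P_k$, (3) also gives
$$\mathbb E|\partial_tH_{k,t}|^2\asymp e^{-2k}\sum_m\frac{\log^2m}m\lesssim\sum_mm^{-2\sigma_k}\asymp e^k.$$
Since $\max_t|H|^2\le\int_0^1(|H|^2+2|H||\partial_tH|)\,dt$, it follows that $\mathbb Ee^{S^*}\lesssim n$.

Let $\Sigma=\sum_t|G_t|^2$. As $\eta p/2=1-p/2$, Hölder's inequality gives
$$\mathbb E\Sigma^{p/2}\le\big(\mathbb E[\Sigma e^{-\eta S^*}]\big)^{p/2}\big(\mathbb Ee^{S^*}\big)^{1-p/2}.\tag{10}$$

Fix $t\in\mathcal T_n$. Let $\widetilde{\mathbb E}$ be expectation for the probability measure proportional to $|H_{n,t}|^2d\mu_1$. Then
$$\mathbb E\big[|G_t|^2e^{-\eta S^*}\big]\asymp e^{-n}\,\widetilde{\mathbb E}\exp\Big(-\frac\eta n\sum_{k=1}^n(S^*-S_k(t))\Big).\tag{11}$$
The new measure is the Poisson measure of $a=x_t^n$. Under it, $z=\varphi_a(w)$ with $w$ uniform on the torus, and
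$$S_k(t)=\sum_{q\in\mathcal P_k}\log|1+\bar a_qw_q|^2.$$
The summands are independent and centred. They have size $O(q^{-1/2})$ and variance $\asymp1/q$.

Let $\ell=\lceil(n/\eta)^{2/3}\rceil$. For $0\le j<\lfloor n/\ell\rfloor$, put
$$U_j=\sum_{j\ell<k\le(j+1)\ell}\big(S_{j\ell}(t)-S_k(t)\big).$$
The part of the sum in (11) over this block is at least $\max(U_j,0)$, and all other terms of that sum are nonnegative. The $U_j$ are independent and centred. By (1), $\widetilde{\mathbb E}U_j^2\asymp\ell^3$ and $\widetilde{\mathbb E}U_j^4\lesssim\ell^6$.

Hölder's inequality gives $\widetilde{\mathbb E}\max(U_j,0)=\frac12\widetilde{\mathbb E}|U_j|\gtrsim\ell^{3/2}$. By the Paley–Zygmund inequality, $U_j\ge c\ell^{3/2}\ge cn/\eta$ with probability at least $c$. So the expectation on the right of (11) is at most
$$(1-c')^{\lfloor n/\ell\rfloor}\lesssim\exp(-c''\eta^{2/3}n^{1/3}).$$

Sum (11) over $t$ and insert the result in (10). This proves (9) up to a factor $n^{1-p/2}$. That factor is absorbed by decreasing $c$, because $\log n=o(n^{1/3})$ and $2-p\lesssim(2-p)^{2/3}$. ∎

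**Proof of the lower bound in Theorem 1(a).** Since $\Lambda_p(N)\ge1$, we may assume that $N$ is large. First let $p\ge\frac12$, and take $n=\lfloor\frac12\log\log N\rfloor$.

The $m$th coefficient of $g_t$ has modulus at most $d_4(m)m^{-1/2}$, where $\zeta(s)^4=\sum d_4(m)m^{-s}$. Summing over products of primes in $\mathcal P_n$,
$$\Delta:=\sum_{m>N}\frac{d_4(m)^2}m\le N^{-e^{-n}/2}\prod_{q\in\mathcal P_n}(1-q^{-2\sigma_n})^{-16}\lesssim\exp(16n-e^n/2).$$
Deleting the terms with $m>N$ changes $g_t(\frac12+iu)$ by at most $\Delta$, and changes $G_t$ by at most $\Delta^{1/2}$ in $L^2$. So (8) with $\varepsilon=0$ and (9) hold for the truncations $\tilde g_t$.

Apply the definition of $\Lambda_p(N)$ to $\sum X_t\tilde g_t$ and take $\mathbf E$. We get
$$\Lambda_p(N)\gtrsim\exp\big(c((2-p)^2n)^{1/3}\big).$$

For $p_0\le p<\frac12$, let $j=\lceil1/(2p)\rceil$, so that $\frac12\le jp<1$. Passing from $f$ to $f^j$ shows that $\Lambda_p(N)\ge\Lambda_{jp}(N^{1/j})$, which gives the result. ∎

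**The example in Theorem 1(b).** The spaces are nested, so we may assume $1\le p<2$. Write $g_{n,t}$ for the functions of Proposition 9, and put
$$f=X_0+\sum_{n\ge1}e^{cn^{1/3}}\sum_{t\in\mathcal T_n}X_{n,t}\,g_{n,t}.$$
For small $c=c(p)$, (9) shows that the expected norms of the terms are summable in $n$. So $f\in\mathcal H^p$ almost surely.

Each $f(s)$ is a complex Gaussian, with variance $V(s)\ge1$. By (8), $V\gtrsim e^{2cn^{1/3}}$ on $\frac12+e^{-n}+i[0,1]$.

Let $\omega_n$ be any fixed probability measures on the lines $\Re s=\frac12+e^{-n}$. The law of $|f(s)|/\sqrt{V(s)}$ does not depend on $s$. So $\int\log(|f|/\sqrt V)\,d\omega_n$ has uniformly bounded fourth moment. By Borel–Cantelli, almost surely
$$\int\log|f|\,d\omega_n=\tfrac12\int\log V\,d\omega_n+o(n^{1/3}).\tag{12}$$
Taking $\omega_n$ to be Lebesgue measure on $\frac12+e^{-n}+i[0,1]$ completes the proof of Theorem 1. ∎

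## 6. Proof of Theorem 2

In this section constants may depend on $p$ and $r$. Put $\kappa=p/2$ and $b=\kappa^{-\theta}$, so that $D(\theta)=1/r_\theta-b/2$.

### The estimate

Let $a$ be $(k,t)$-admissible of type 2. We claim that every polynomial $G$ satisfies
$$|G(a)|\lesssim e^{bk/2}\|G\|_2^{1-\theta}\|G\|_p^\theta.\tag{13}$$
Let $h(\lambda)$ be the value of $G$ at the point obtained from $a$ by multiplying the coordinates with $q>8p$ by $\lambda$. For $|\lambda|^2\le\kappa$ these coordinates have modulus at most $\frac12$. Lemma 5, with $A$ the whole torus, gives
$$|h(\lambda)|\lesssim e^{k|\lambda|^2/2}\|G\|_2,\qquad|h(\lambda)|\lesssim e^{k|\lambda|^2/p}\|G\|_p.$$
Use the first bound on $|\lambda|^2=\kappa^{-\theta}$ and the second on $|\lambda|^2=\kappa^{1-\theta}$. Both exponential factors equal $e^{bk/2}$. Hadamard's three circles theorem at $\lambda=1$ gives (13).

Lemma 8 shows that $\int_0^1\|F_{k,t}\|_v^v\,dt\lesssim e^{-k}\|f\|_p^v$ for $v=2$ and for $v=p$. Apply (13) to $F_{k,t}$ and use Hölder's inequality in $t$. This gives
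$$M_{r_\theta}(f_k,\sigma_k)\lesssim e^{-D(\theta)k}\|f\|_p.$$

The function $\exp(e^{k-1}s)f_k(s)$ is bounded in $\Re s\ge\sigma_k$. Its Poisson representation yields
$$M_{r_\theta}(f_k,\sigma_k+y)\le\exp(-ye^{k-1})M_{r_\theta}(f_k,\sigma_k)\qquad(y\ge0).$$
Cauchy's formula on circles of radius $e^{-k}/4$ now gives
$$M_{r_\theta}(f',\tfrac12+\varepsilon)\lesssim\sum_ke^{(1-D(\theta))k}\exp(-\varepsilon e^{k-1})\|f\|_p\lesssim\varepsilon^{D(\theta)-1}\|f\|_p.$$
Since $M_r\le M_{r_\theta}$ for $r\le r_\theta$, the estimate follows.

### Sharpness

Fix the $\theta$ that attains $D_{p,r}$, and put
$$\gamma=\frac{\kappa b\log\kappa}{\kappa-1},\qquad\delta=b-b\log b-\gamma=b-\frac{2\gamma}{r_\theta}.$$
The function $D$ is concave, vanishes at $0$ and $1$, and has derivative $D'(\theta)=\frac12(1-\frac1\kappa)(\gamma-1)$. So either $\gamma=1$, or $\gamma<1$ and $r_\theta=r$. In both cases
$$\frac\delta2-\frac{1-\gamma}r=-D_{p,r}.\tag{14}$$
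Direct substitution gives
$$v\delta+vb(\log(vb)-1)=-\gamma\qquad\text{for }v=1\text{ and }v=\kappa.\tag{15}$$
When $r\le2$ we have $\gamma=1$, and (14) and (15) give the formula stated after Theorem 2.

*The test functions.* Take large integers $R$ and $J$. Let $n=JR$, $\ell=\lceil bR\rceil$ and $\mathcal T=e^{-\gamma n}\mathbb Z\cap[0,1]$. Constants depend on $R$ only where indicated. For $t\in\mathcal T$ define
$$\xi_{j,t}=\langle z,\,x_t^{jR}-x_t^{(j-1)R}\rangle,\qquad G_t=\prod_{j=1}^Je^{\delta R/2}(\xi_{j,t}/R)^\ell.$$
Let $g_t$ be the corresponding Dirichlet polynomials, and put $f=\sum_t X_tg_t$.

Let $s=\frac12+e^{-n}+iu$ with $|u-t|\le\frac12e^{-n}$. The terms of $\xi_{j,t}(s)=\sum q^{-1/2+it-s}$ have arguments at most $\frac12e^{jR-n}$ in absolute value. By (1),
$$|\xi_{j,t}(s)|\ge\big(R-O(e^{-(j-1)R})\big)\exp(-2e^{jR-n}),$$
so $|g_t(s)|\gtrsim_Re^{\delta n/2}$.

Each quotient $-\xi'_{j,t}(s)/\xi_{j,t}(s)$ has argument in $[-1,1]$, and the one with $j=J$ has modulus $\gtrsim e^{n-R}$. Hence $|g_t'(s)|\gtrsim_Re^{n+\delta n/2}$. The points $u\in[0,1]$ covered in this way have measure $\gtrsim e^{(\gamma-1)n}$. By (14),
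$$\big(\mathbf E\,M_r(f',\tfrac12+e^{-n})^r\big)^{1/r}\gtrsim_Re^{(1-D_{p,r})n}.\tag{16}$$

We will prove that
$$(\mathbf E\|f\|_p^p)^{2/p}\asymp\Big\|\sum_t|G_t|^2\Big\|_\kappa\lesssim_Rn\,(CR)^J.\tag{17}$$
Suppose the theorem held with some exponent $D^*$ in place of $D_{p,r}$. Letting $J\to\infty$ in (16) and (17) would give $D^*\le D_{p,r}+\log(CR)/(2R)$. Letting $R\to\infty$ then proves sharpness.

*Proof of (17).* Let $\omega(\xi)=e^{\delta R}|\xi/R|^{2\ell}$, so that $|G_t|^2=\prod_j\omega(\xi_{j,t})$. Let $d\lambda$ be normalized arc length on $\mathbb T$. We have $\int_{\mathbb T}e^{2c\Re(\lambda\xi)}d\lambda=\sum_i(c|\xi|)^{2i}/i!^2$. Stirling's formula therefore gives
$$(c|\xi|)^{2y}\lesssim y\,(y/e)^{2y}\int_{\mathbb T}e^{2c\Re(\lambda\xi)}d\lambda,$$
first for integers $y\ge1$, and then for real $y\ge1$ by taking geometric means. Choose $y=v\ell$ and $c^2=y/R$. By (15),
$$\omega(\xi)^v\le CRe^{-\gamma R}\int_{\mathbb T}e^{2c\Re(\lambda\xi)-c^2R}\,d\lambda\qquad(v=1,\kappa).$$

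Fix an integer $M>\kappa$, and let $\omega_0=\max(\omega,\omega^\kappa)$. Suppose $u_1,\dots,u_h\in[0,1]$, with $h\le M$, have mutual distances at least $e^{-(j-1)R}$. By (2), the vectors defining the $\xi_{j,u_i}$ have squared norms $R+O(1)$ and mutual inner products $O(1)$. Since $\mathbb Ee^{2\Re\langle z,y\rangle}\le e^{\|y\|^2}$ for every vector $y$, we obtain
$$\mathbb E\prod_{i=1}^h\omega_0(\xi_{j,u_i})\le(CRe^{-\gamma R})^h.\tag{18}$$

Let $\omega_1=\min(\omega,\omega^{\kappa/M})$, and define $\vartheta$ by $1/\kappa=1-\vartheta+\vartheta/M$. Then
$$\omega=\omega_0^{1-\vartheta}\omega_1^\vartheta,\qquad \omega_1^i\le\omega_0\quad(1\le i\le M).$$
Put $W^0_t=\prod_j\omega_0(\xi_{j,t})$ and $W^1_t=\prod_j\omega_1(\xi_{j,t})$. Hölder's inequality gives
$$\Big\|\sum_t|G_t|^2\Big\|_\kappa\le\Big\|\sum_tW_t^0\Big\|_1^{1-\vartheta}\Big\|\sum_tW^1_t\Big\|_M^\vartheta.$$
Different values of $j$ involve disjoint sets of primes. So (18) with $h=1$ gives $\|\sum W_t^0\|_1\lesssim(CR)^J$.

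For the other norm, take $t_1\le\dots\le t_M$ in $\mathcal T$. For each $j$, cut this list into clusters at the gaps of length at least $e^{-(j-1)R}$. By AM–GM, the product of $\omega_1(\xi_{j,t_i})$ over a cluster is at most the average of $\omega_0(\xi_{j,t_i})$ over that cluster. So (18) applies with $h$ equal to the number of clusters.

A gap of length $y>0$ is cut for at least $(n-\log\frac1y-R)/R$ values of $j$. Therefore
$$\mathbb E\prod_{i=1}^MW^1_{t_i}\le(CR)^{MJ}e^{-\gamma n}\prod_{i<M}\min\big\{1,\ e^R\big(e^n(t_{i+1}-t_i)\big)^{-\gamma}\big\}.$$
A nonzero gap equals $le^{-\gamma n}$ for an integer $1\le l\le e^{\gamma n}$, and then $(le^{(1-\gamma)n})^{-\gamma}\le1/l$. Summing over $t_1$ and the gaps gives $\|\sum W_t^1\|_M^M\lesssim_Rn^{M-1}(CR)^{MJ}$. This proves (17) and Theorem 2. ∎

## 7. Proof of Theorem 3

Let $\alpha=\beta+1$. Since $\alpha>1$, we can choose $\alpha^{-1/2}<\vartheta<\vartheta'<1$. Constants in this section depend only on $\beta$.

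Fix $\eta\in[1/e,1]$, and take $n$ so large that $\mathcal P_n$ contains all primes occurring in $f$. On $\mathcal V=\{0,\dots,n\}\times[0,1]$, let $\nu$ be the measure equal to $e^k\,dt$ on the $k$th interval. For $v=(k,t)$, let $a(v)$ be the type 1 vector with $\varepsilon=\eta e^{-k}$, and define the score
$$Y_v(z)=\Re\langle z,x_t^k\rangle-\vartheta k.$$
We will localize evaluation at $a(v)$ to a set on which few points of $\mathcal V$ score as high as $v$.

Let $T_v$ be the circled set of those $w$ for which
$$\Re\langle\varphi_{a(v)}(\lambda w),\,x_t^k-x_t^h\rangle\ge\vartheta'(k-h)-K\qquad(\lambda\in\mathbb T,\ 0\le h\le k).$$
Apply Lemma 6 with $y=x_t^h-x_t^k$ and $c=1-\vartheta'$. It bounds the measure of the complement of $T_v$ by $C\sum_{i\ge0}\sqrt{1+i}\,e^{-c^2i-2cK}$. Fix $K$ so large that $\mathbb P(T_v)\ge\frac34$.

Define the rotation invariant function
$$N_v(w)=\nu\{v'\in\mathcal V:\ Y_{v'}\ge Y_v\text{ at }\varphi_{a(v)}(\lambda w)\text{ for some }\lambda\in\mathbb T\}.$$
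For $v'=(l,u)$ put
$$h=\min\{k,\,l,\,\lfloor\log\tfrac1{|t-u|}\rfloor\},\qquad i=k-h,\qquad j=l-h,\qquad y=x_u^l-x_t^h.$$
By (2), $\|y\|^2=j+O(1)$ and $\langle x_t^k,y\rangle=O(1)$. If $w\in T_v$ and $Y_{v'}\ge Y_v$ at $z=\varphi_{a(v)}(\lambda w)$, then
$$\Re\langle z,y\rangle\ge\vartheta j+(\vartheta'-\vartheta)i-K.$$
The points $v'$ with given $i$ and $j$ have $\nu$-measure at most $2e^j$. Lemma 6 with $c=\alpha\vartheta$ gives
$$\int_{T_v}N_v\,d\mu_\alpha\le C\sum_{i,j\ge0}\sqrt{1+j}\;e^{(1-\alpha\vartheta^2)j-2\alpha\vartheta(\vartheta'-\vartheta)i}=:K'<\infty.$$
So the circled set $A_v=\{w\in T_v:N_v(w)\le4K'\}$ has measure at least $\frac12$. Put $E_v=\varphi_{a(v)}(A_v)$.

Fix $z$. If $z\in E_v$, then the set $\{v':Y_{v'}(z)\ge Y_v(z)\}$ contains $v$ and has $\nu$-measure at most $4K'$. These are superlevel sets of a single function, so their union also has measure at most $4K'$. Thus $\nu\{v:z\in E_v\}\le4K'$ for every $z$.

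Lemma 5 and (3) now give
$$\sum_{k=0}^ne^{-\beta k}\int_0^1|f(\tfrac12+\eta e^{-k}+it)|^pdt\lesssim\int_{\mathcal V}\int_{E_v}|F|^p\,d\mu_\alpha\,d\nu(v)\le4K'\|f\|^p_{\mathcal A_\beta^p}.$$
Let $n\to\infty$ and integrate over $\eta$. ∎

## 8. Proof of Corollary 4

**(a)** Choose a real $s_0\ge2$ with $f(s_0)\ne0$. Let $\omega_\varepsilon$ be harmonic measure at $s_0$ for the half-plane $\Re s>\frac12+\varepsilon$. The function $f$ is bounded there and analytic across the boundary. So its only singular inner factor is $m_0^{-(s-1/2-\varepsilon)}$, where $m_0$ is the index of its first nonzero coefficient.

The Green function with pole at $s_0$ is $\asymp_f(\Re\rho-\frac12-\varepsilon)/|\rho|^2$ at each zero $\rho$ in this half-plane. Canonical factorization therefore gives
$$Z_f(\varepsilon)\asymp_f\int\log|f|\,d\omega_\varepsilon+O_f(1).$$
The integral is $\lesssim\log(1+M_p(f,\frac12+\varepsilon)^p)$, so Theorem 1(b) gives the upper bound.

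For the lower bound, take the random function of §5 and $s_0=2$. Apply (12) to the measures $\omega_{e^{-n}}$. This gives $Z_f(e^{-n})\gtrsim n^{1/3}$ for large $n$, and $Z_f$ is monotone.

**(b)** Let
$$S=\{\tfrac12+2^{-j}+imj^22^{-j}:\ j\ge1,\ 0\le m\le2^j/j^2\}.$$
This sequence is hyperbolically separated, and
$$\sum_{s\in S\cap Q}(\Re s-\tfrac12)\le\sum_{2^{-j}\le\ell}(2^{-j}+\ell/j^2)\lesssim\ell.$$
So it is a classical interpolating sequence, by the theorems of Carleson and Shapiro–Shields.

Suppose $f\in\mathcal H^p$, $p>2$, vanishes at all but finitely many points of $S$. For large $j$, integrate $f'$ from the zeros on the $j$th line and use Theorem 2:
$$\|f(\tfrac12+2^{-j}+i\,\cdot)\|_{L^2[0,1]}\le j^22^{-j}M_2(f',\tfrac12+2^{-j})\lesssim j^22^{-jD_{p,2}}\to0.$$
By [HLS], $f(s)/s$ lies in the classical space $H^2(\mathbb C_{1/2})$. Its boundary values vanish on an interval, so $f=0$.

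**(c)** Apply the sub-mean value inequality on Whitney squares. The region $\Re s-\frac12\asymp e^{-n}$ contributes
$$\lesssim e^{-Cn^{1/3}}\sup_{\varepsilon\asymp e^{-n}}M_p(f,\tfrac12+\varepsilon)^p$$
to $\int|f|^pd\nu$. For large $C$ these terms sum to $O(\|f\|_p^p)$, by Theorem 1(b).

For the converse, take $f$ and $c$ from Theorem 1(b). Let $\nu$ be the sum over $n$ of $e^{-pcn^{1/3}}$ times Lebesgue measure on $\frac12+e^{-n}+i[0,1]$. Then $\nu(Q)\lesssim\ell\exp(-\frac{pc}2(\log\frac1\ell)^{1/3})$, while $\int|f|^pd\nu=\infty$ by Jensen's inequality.

**(d)** Sufficiency follows from Theorem 3 and the sub-mean value inequality on Whitney squares. For necessity, let $w$ be the centre of a small square $Q$, and test on $f(s)=\zeta(s+\bar w)^{2(\beta+1)/p}$. Then
$$\|f\|^p_{\mathcal A^p_\beta}=\zeta(2\Re w)^{\beta+1}\asymp\ell^{-\beta-1},$$
while $|f|^p\asymp\ell^{-2\beta-2}$ on $Q$. Hence $\nu(Q)\lesssim\ell^{\beta+1}$. ∎
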